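\documentclass[runningheads,envcountsame,envcountsect]{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\spnewtheorem{maintheorem}[theorem]{Main Theorem}{\bfseries}{\itshape}
\spnewtheorem{assumption}{Assumption}{\bfseries}{\itshape}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}

\title{Mann Iteration and Ergodic Averages\\ Converge in Every Uniformly Convex Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Mann Iteration and Ergodic Averages in Uniformly Convex Spaces}
\institute{}
\maketitle

\begin{abstract}
Averaging is the standard way to make the iteration of a non-expansive
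function converge to a fixpoint. In infinite dimension its success depends on
the geometry of the space. Since the theorems of Reich and Bruck from 1979, weak
convergence of Mann iteration, and of the ergodic averages of Kleene iteration,
has been known in uniformly convex Banach spaces only under a further hypothesis
such as differentiability of the norm. We prove that no further hypothesis is
needed. Both results hold in every uniformly convex Banach space, even if the
function is known only through approximations with summable errors. They follow
from one convergence principle, whose proof treats late iterates as additional
fixpoints. We also determine exactly which parameters make the dampened Mann
iteration of Baldan et al.\ converge on all uniformly convex spaces.
Non-summable dampening can fail already in the plane, for a monotone and
non-expansive function that takes negative values.
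\end{abstract}

\section{Introduction}
\label{se:intro}

The meaning of a recursive definition, the value of a game and the solution of
an optimisation problem are often fixpoints of a function $f$ that is
non-expansive but not contractive. Plain iteration $x_{n+1}=f(x_n)$, called
Kleene or Picard iteration, may then cycle forever, as it does for $f(x)=-x$.
There are two classical remedies. One can average the Kleene iterates
afterwards, or one can average at every step, which gives Mann
iteration~\cite{Mann,Kras}.

Baldan, Gurke, K\"onig, Padoan and Wittbold~\cite{BGKPW} study the second remedy
in the form
\begin{equation}
  \label{eq:mann}
  x_{n+1}=(1-\beta_n)\bigl(\alpha_n x_n+(1-\alpha_n)f_n(x_n)\bigr),
\end{equation}
where $f_n$ approximates $f$ and $1-\beta_n$ is a dampening factor. For monotone
functions on $\R_{\ge0}^d$ with the supremum norm, they show that suitable
parameters lead to the least fixpoint. They also point out an obstacle to using
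the general theory of Mann iteration: its theorems make strong demands on the
norm, such as smoothness and uniform convexity. In finite dimension, compactness
and order can take the place of these demands. With infinitely many states the
iteration runs in a function space, and one has to know which demands are real.

Consider the undampened iteration, with $\beta_n=0$ and $f_n=f$. Convergence in
norm can fail even in Hilbert space~\cite{GL}. The appropriate goal is therefore
\emph{weak} convergence, i.e., convergence of every continuous linear
observation of $x_n$. In a uniformly convex Banach space, the residuals
$\|x_n-f(x_n)\|$ tend to $0$ whenever $f$ has a fixpoint and
$\sum_n\alpha_n(1-\alpha_n)=\infty$~\cite{Groetsch}. Every weak cluster point is
then a fixpoint~\cite{Browder}. What is missing is a reason why there cannot be
two cluster points.

Reich~\cite{Reich} gave one in 1979, assuming in addition that the norm is
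Fr\'echet differentiable. Under the same assumption, Bruck~\cite{Bruck79} and
Reich~\cite{Reich} extended Baillon's nonlinear ergodic theorem~\cite{Baillon},
which says that in Hilbert space the averages of the Kleene iterates converge
weakly. Differentiability can be traded for Opial's
condition~\cite{Opial,Hirano} or for the Kadec--Klee property of the dual
space~\cite{GKKR,KKR}. To our knowledge, it has remained open whether uniform
convexity alone suffices.

\paragraph{Aim of the paper.}
We answer both parts of the following question positively.

\smallskip\noindent
\fbox{\parbox{0.96\textwidth}{\textsc{Convergence without smoothness:} Let $f$
be a non-expansive function on a closed convex subset of a uniformly convex
Banach space, and let $f$ have a fixpoint. Do (a)~the Mann iterates and (b)~the
averages of the Kleene iterates converge weakly to a fixpoint?}}

\paragraph{Simple spaces escape the known theorems.}
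Recall that Opial's condition asks that $y_k\wto0$ and $x\neq0$ imply
$\liminf\|y_k\|<\liminf\|y_k-x\|$. The Kadec--Klee property asks that weak and
norm convergence agree on the unit sphere.

\begin{example}[A corner in the norm]
\label{ex:corner}
Equip $L^2[0,1]$ with $\|x\|=\|x\|_2+\|x\|_1$. This norm is uniformly convex
(Lemma~\ref{le:sum}), but it meets none of the three additional hypotheses.

Let $x$ be the indicator function of $[0,\frac12]$ and let $r_k$ be the
Rademacher functions. The functionals given by $x/\|x\|_2+x+r_k(1-x)$ have norm
$1$ and attain it at $x/\|x\|$. They converge weakly, but not in norm, to
$x/\|x\|_2+x$, which also has norm $1$. So the norm is not differentiable, and
the dual lacks the Kadec--Klee property.

Next let $\psi$ have period $1$, with value $1$ on $[0,\frac23)$ and $-2$ on
$[\frac23,1)$. Then $y_k(t)=\psi(kt)$ tends weakly to $0$, while
$\|y_k-\frac12\|=\frac83<\frac43+\sqrt2=\|y_k\|$. So Opial's condition fails.
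\end{example}

\paragraph{Late iterates as fixpoints.}
Suppose that $p$ and $q$ are weak cluster points. The classical argument shows
that $\|tx_n+(1-t)z-p\|$ converges for every fixpoint $z$, and then
differentiates at $t=0$. We start from the observation that $z$ need not be a
fixpoint. An average of much later iterates serves equally well, since it hardly
moves during the steps under consideration.

Now take $N$ widely spaced iterates from a subsequence that tends weakly to $p$.
For large $N$ their average is close to $p$ in norm. By the observation, the
\emph{earliest} of them can be exchanged for $q$ without moving the average
further from $p$. After that the second one is the earliest, and it can be
exchanged too. After $N$ exchanges the average has become $q$, so $q$ is close
to $p$.

\smallskip
Our contributions are the following.
\begin{itemize}
\item A weak convergence principle for sequences of non-expansive functions on
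  uniformly convex spaces (Section~\ref{se:principle}).
\item Weak convergence of Mann iteration in all such spaces, for known,
  approximated and sampled functions (Section~\ref{se:mann}).
\item The nonlinear ergodic theorem in all such spaces, in discrete and in
  continuous time (Section~\ref{se:ergodic}).
\item An exact description of the parameters for which \eqref{eq:mann} converges
  in all such spaces, and examples that separate the roles of convexity and
  smoothness (Section~\ref{se:limits}).
\end{itemize}
The principle is proved in the main text. All remaining proofs are in the
appendix.

\section{Preliminaries and Notation}
\label{se:prelim}

\subsection{Uniformly Convex Spaces}

Banach spaces are real and non-zero. A function $g$ is \emph{non-expansive} if
$\|g(x)-g(y)\|\le\|x-y\|$ for all $x,y$. A Banach space $X$ is \emph{uniformly
convex} if
\[
  \delta(\eps)=\inf\bigl\{1-\tfrac12\|a+b\| \;\big|\; \|a\|,\|b\|\le1,\ \|a-b\|\ge\eps\bigr\}
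\]
is positive for all $\eps\in(0,2]$. For $t\le\frac12$ we have
$ta+(1-t)b=2t\frac{a+b}2+(1-2t)b$. By symmetry it follows that, for all
$t\in[0,1]$,
\begin{equation}
  \label{eq:uc}
  \|a\|,\|b\|\le r,\ \ \|a-b\|\ge\eps r
  \quad\Longrightarrow\quad
  \|ta+(1-t)b\|\le r\bigl(1-2t(1-t)\delta(\eps)\bigr).
\end{equation}

\begin{assumption}
\label{as:space}
$X$ is a uniformly convex Banach space and $C\subseteq X$ is non-empty, closed
and convex.
\end{assumption}

This assumption is in force up to the end of Section~\ref{se:ergodic}. We write
$x_n\wto p$ if $\varphi(x_n)\to\varphi(p)$ for all $\varphi$ in the dual $X^*$.
A \emph{weak cluster point} is the weak limit of a subsequence.

We use two textbook facts. First, $X$ is reflexive. Hence a bounded sequence in
$C$ has a weak cluster point, all such points lie in $C$, and the sequence
converges weakly if there is only one. Second, a continuous convex function
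$\Psi\colon X\to\R$ satisfies $\Psi(q)\le\liminf\Psi(y_n)$ whenever $y_n\wto q$.

The norms in our examples come from a well-known construction.

\begin{lemma}
\label{le:sum}
The sum of a Hilbert norm and a continuous seminorm is a uniformly convex norm.
\end{lemma}

The next lemma is due to Bruck~\cite{Bruck79}. It says that a non-expansive
function which almost preserves the length of a segment is almost affine on it.
It matters that $\eta$ does not depend on the function.

\begin{lemma}[Almost isometric implies almost affine]
\label{le:affine}
For all $R,\eps>0$ there is $\eta>0$ with the following property. Let
$g\colon C\to C$ be non-expansive, and let $x,y\in C$ satisfy $\|x-y\|\le R$ and
$\|x-y\|-\|g(x)-g(y)\|\le\eta$. Then, for all $t\in[0,1]$,
\[
  \|g(tx+(1-t)y)-t\,g(x)-(1-t)\,g(y)\|\le\eps .
\]
\end{lemma}

\subsection{Limits Along Ultrafilters}

Let $\V$ be an ultrafilter on a set $I$. Every bounded real family
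$(h_i)_{i\in I}$ has a limit $\lim_\V h_i$, and this limit is linear and
monotone in the family. A property holds for \emph{most} $i$ if it holds on a
set in $\V$. If $\lim_\V h_i<c$, then $h_i<c$ for most $i$. Finitely many
properties that each hold for most $i$ hold together for most $i$.

Given a free ultrafilter $\U$ on $\N_0$ and a bounded
$h\colon\N_0^N\to\R$, we write
\[
  \Lim_{k_1,\dots,k_N}h
  \;=\;\lim_{k_1\to\U}\ \lim_{k_2\to\U}\cdots\lim_{k_N\to\U}h(k_1,\dots,k_N).
\]
This is the limit along an ultrafilter on $\N_0^N$, namely the $N$-fold product
of $\U$. Variables on which $h$ does not depend can be dropped. The order of the
limits matters, and one should think of $k_1\ll k_2\ll\dots\ll k_N$.

The following is a version of Kakutani's theorem~\cite{Kakutani} that uniformly
convex spaces have the Banach--Saks property.

\begin{lemma}[Averages of widely spaced terms]
\label{le:kakutani}
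Let $(x_k)$ be bounded and let a subsequence converge weakly to $p$. Let $\U$ be
a free ultrafilter that contains the index set of this subsequence, and put
\[
  r_N=\Lim_{k_1,\dots,k_N}\Bigl\|\frac{x_{k_1}+\dots+x_{k_N}}{N}-p\Bigr\| .
\]
Then $r_{2N}\le(1-\delta(\frac12))\,r_N$. In particular, $\inf_{N\ge2}r_N=0$.
\end{lemma}

\section{A Weak Convergence Principle}
\label{se:principle}

\subsection{Almost-Orbits and Stationary Families}

Let $(g_n)_{n\in\N_0}$ be a sequence of non-expansive functions $C\to C$. For
$m\le n$ we write $g_{m,n}=g_{n-1}\circ\dots\circ g_m$, with $g_{m,m}=\id$. To
allow for approximations we use almost-orbits, in the sense of Miyadera and
Kobayasi~\cite{MK}.

\begin{definition}[Almost-orbit]
A bounded sequence $(x_n)$ in $C$ is an \emph{almost-orbit} of $(g_n)$ if
\[
  e_m=\sup_{n\ge m}\|x_n-g_{m,n}(x_m)\|
\]
tends to $0$. It is \emph{asymptotically regular} if
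$\lim_{n\to\infty}\|g_j(x_n)-x_n\|=0$ for every fixed $j$.
\end{definition}

By non-expansiveness, $e_m\le\sum_{n\ge m}\|x_{n+1}-g_n(x_n)\|$. So a bounded
sequence with summable one-step errors is an almost-orbit.

The following objects will stand in for fixpoints.

\begin{definition}[Stationary family]
Let $\V$ be an ultrafilter on $I$ and let $g\colon C\to C$. A bounded family
$(w_i)_{i\in I}$ in $C$ is \emph{stationary for $g$} if
$\lim_\V\|g(w_i)-w_i\|=0$.
\end{definition}

\begin{lemma}
\label{le:stationary}
Let $g\colon C\to C$ be non-expansive.
\begin{enumerate}
\item[(1)] A finite convex combination of families that are stationary for $g$,
  with respect to the same ultrafilter, is stationary for $g$.
\item[(2)] \emph{(Browder~\cite{Browder})} If $(x_k)$ is a bounded sequence in
  $C$ with $\|g(x_k)-x_k\|\to0$, then all its weak cluster points are fixpoints
  of $g$.
\end{enumerate}
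\end{lemma}

If the family is a single common fixpoint, the next lemma is the one on which
the classical proofs rest~\cite{Reich,Bruck79}. Their argument carries over to
stationary families.

\begin{lemma}[Mixing with a stationary family]
\label{le:mix}
Let $(x_n)$ be an almost-orbit of $(g_n)$, let $p$ be a common fixpoint of the
$g_n$, and let $(w_i)$ be stationary for every $g_n$ with respect to $\V$. Then,
for each $t\in[0,1]$, the sequence
\[
  a_n=\lim_\V\|t\,x_n+(1-t)\,w_i-p\|
\]
converges as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $R>0$ bound all distances $\|x_n-w_i\|$, and put $d_n=\lim_\V\|x_n-w_i\|$.
Fix $m\le n$ and write $g=g_{m,n}$. By non-expansiveness,
$\|g(w_i)-w_i\|\le\sum_{j=m}^{n-1}\|g_j(w_i)-w_i\|$, so $(w_i)$ is stationary
for $g$. Since $\|x_n-g(x_m)\|\le e_m$, we obtain
\begin{equation}
  \label{eq:d}
  d_n-e_m\;\le\;\lim_\V\|g(x_m)-g(w_i)\|\;\le\;d_m .
\end{equation}
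Thus $d_n\le d_m+e_m$ for all $n\ge m$. As $e_m\to0$, the sequence $(d_n)$
converges.

Let $\eps>0$ and take $\eta$ from Lemma~\ref{le:affine}. Choose $m_0$ such that
$e_m\le\eps$ and $d_m-d_n+e_m<\eta$ whenever $n\ge m\ge m_0$. For such $m,n$ and
$g=g_{m,n}$, inequality~\eqref{eq:d} shows that
$\|x_m-w_i\|-\|g(x_m)-g(w_i)\|<\eta$ for most $i$. For these $i$,
Lemma~\ref{le:affine} and $g(p)=p$ give
\begin{align*}
  \|t\,g(x_m)+(1-t)\,g(w_i)-p\|
  &\le\|g(t\,x_m+(1-t)\,w_i)-g(p)\|+\eps\\
  &\le\|t\,x_m+(1-t)\,w_i-p\|+\eps .
\end{align*}
The limit of the left-hand side along $\V$ is at least $a_n-e_m$. Hence
$a_n\le a_m+2\eps$ for all $n\ge m\ge m_0$, and
$\limsup a_n\le\liminf a_n+2\eps$. \qed
\end{proof}

\subsection{Uniqueness of the Weak Cluster Point}

We can now carry out the exchange argument of the introduction.

\begin{maintheorem}[Weak convergence principle]
\label{th:principle}
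Under Assumption~\ref{as:space}, let $(g_n)$ be a sequence of non-expansive
functions $C\to C$. Every asymptotically regular almost-orbit of $(g_n)$
converges weakly to a common fixpoint of the $g_n$.
\end{maintheorem}

\begin{proof}
Let $p$ and $q$ be weak cluster points of the almost-orbit $(x_k)$. Both are
common fixpoints by Lemma~\ref{le:stationary}(2). It suffices to show $p=q$.

Choose $\U$ for the point $p$ as in Lemma~\ref{le:kakutani}. Fix $N\ge2$, and
for $0\le j\le N$ put
\[
  c_j=\Lim_{k_{j+1},\dots,k_N}
  \Bigl\|\frac{j\,q+x_{k_{j+1}}+\dots+x_{k_N}}{N}-p\Bigr\| .
\]
Then $c_0=r_N$ and $c_N=\|q-p\|$. We claim that $c_{j+1}\le c_j$ for all $j<N$.

Consider the family
\[
  w=\frac{j\,q+x_{k_{j+2}}+\dots+x_{k_N}}{N-1},
\]
indexed by $(k_{j+2},\dots,k_N)$ with the product ultrafilter. For $j=N-1$ it is
the single point $q$. The constant family $q$ is stationary for every $g_n$. So
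is each family $x_{k_l}$, by asymptotic regularity and because $\U$ is free. By
Lemma~\ref{le:stationary}(1), their convex combination $w$ is stationary for
every $g_n$. Define
\[
  \Psi(y)=\Lim_{k_{j+2},\dots,k_N}
  \Bigl\|\frac1N\,y+\Bigl(1-\frac1N\Bigr)w-p\Bigr\|
  \qquad(y\in X).
\]
This function is convex and Lipschitz. Since $k_{j+1}$ is the outermost variable
in $c_j$, we have
\[
  c_j=\lim_{k\to\U}\Psi(x_k)
  \qquad\text{and}\qquad
  c_{j+1}=\Psi(q).
\]

By Lemma~\ref{le:mix} with $t=1/N$, the \emph{whole} sequence $\Psi(x_k)$
converges. Its limit is therefore $c_j$, and we may compute this limit along a
subsequence that tends weakly to $q$. As $\Psi$ is continuous and convex, this
gives $\Psi(q)\le c_j$, which is the claim.

Hence $\|q-p\|=c_N\le c_0=r_N$ for every $N\ge2$, and Lemma~\ref{le:kakutani}
yields $p=q$. \qed
\end{proof}

\section{Mann Iteration for Known and Approximated Functions}
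\label{se:mann}

A \emph{scheme} is a pair of sequences $\alpha_n\in[0,1]$ and
$\beta_n\in[0,1)$. Unlike~\cite{BGKPW}, we do not build the condition
$\sum_n\beta_n=\infty$ into the definition.

\begin{assumption}
\label{as:mann}
We have $0\in C$, the function $f\colon C\to C$ is non-expansive and has a
fixpoint, and $f_n\colon C\to C$ are arbitrary functions. The sequence $(x_n)$
is generated by~\eqref{eq:mann} from some $x_0\in C$.
\end{assumption}

If all $\beta_n$ vanish, the requirement $0\in C$ can be met by a translation.

\begin{maintheorem}[Mann iteration]
\label{th:mann}
Under Assumptions~\ref{as:space} and~\ref{as:mann}, suppose that
\begin{equation}
  \label{eq:params}
  \sum_n\alpha_n(1-\alpha_n)=\infty,\qquad \sum_n\beta_n<\infty,
\end{equation}
and $\sum_n(1-\alpha_n)\,\|f_n(x_n)-f(x_n)\|<\infty$. Then $(x_n)$ is bounded,
$\|x_n-f(x_n)\|\to0$, and $(x_n)$ converges weakly to a fixpoint of $f$.
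\end{maintheorem}

The proof applies Theorem~\ref{th:principle} to
$g_n=\alpha_n\,\id+(1-\alpha_n)f$. For $\beta_n=0$ and $f_n=f$, the statement is
Reich's theorem without its differentiability hypothesis. The condition on the
approximations holds in particular under the \emph{normal convergence}
of~\cite{BGKPW}, that is, if $\sum_n\sup_{x\in C}\|f_n(x)-f(x)\|<\infty$.

In model-free learning one has a single noisy sample of $f$ per step, and the
errors do not tend to $0$. The averaging device of Bravo and
Cominetti~\cite{BC} reduces this case to the previous one.

\begin{corollary}[Sampled functions]
\label{co:sampled}
Let $X$ be separable and uniformly convex, and let $f\colon X\to X$ be
non-expansive with a fixpoint. Let $(\xi_n)_{n\ge1}$ be a martingale difference
sequence in $X$ with $\sup_n\E\|\xi_n\|^2<\infty$, and let
\[
  x_{n+1}=x_n+\frac1{n+1}\bigl(f(x_n)+\xi_{n+1}-x_n\bigr).
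\]
Then, almost surely, $(x_n)$ converges weakly to a fixpoint of $f$.
\end{corollary}

\section{Kleene Iteration and the Ergodic Theorem}
\label{se:ergodic}

Let $f\colon C\to C$ be non-expansive. An \emph{almost-orbit of $f$} is an
almost-orbit of the constant sequence $g_n=f$. If $f$ has a fixpoint, every
Kleene iteration is one. So is every approximated iteration $x_{n+1}=f_n(x_n)$
in $C$ with $\sum_n\|f_n(x_n)-f(x_n)\|<\infty$.

These sequences need not be asymptotically regular, so the principle does not
apply to them directly. We will apply it to their averages, using the following
known fact (cf.~\cite{Bruck79,MK}).

\begin{lemma}
\label{le:convex}
A finite convex combination of almost-orbits of $f$ is an almost-orbit of $f$.
\end{lemma}

\begin{maintheorem}[Nonlinear ergodic theorem]
\label{th:ergodic}
Under Assumption~\ref{as:space}, let $f\colon C\to C$ be non-expansive and let
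$(x_n)$ be an almost-orbit of $f$. Then there is a fixpoint $p$ of $f$ such that
\[
  \lim_{N\to\infty}\ \sup_{k\ge0}\
  \Bigl|\varphi\Bigl(\frac1N\sum_{i=0}^{N-1}x_{k+i}-p\Bigr)\Bigr|=0
  \qquad\text{for all }\varphi\in X^* .
\]
In particular, if $f$ has a fixpoint, then $\frac1N\sum_{i<N}f^i(x)$ converges
weakly to a fixpoint for every $x\in C$.
\end{maintheorem}

\begin{proof}[sketch; details in the appendix]
Let $z_j$ be the average of $2^j$ consecutive terms, starting at a sufficiently
late time $k_j$. Up to a summable error, $z_{j+1}$ is the image of $z_j$ under
the average of two powers of $f$. Moreover, $\|f(z_j)-z_j\|\to0$. By
Theorem~\ref{th:principle}, $(z_j)$ converges weakly. This holds for \emph{every}
non-decreasing choice of sufficiently late starting times, which forces the
convergence to be uniform in the starting time. \qed
\end{proof}

Lorentz's Tauberian argument~\cite{Lorentz} now tells us exactly when Kleene
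iteration converges without any averaging.

\begin{corollary}[Kleene iteration]
\label{co:kleene}
An almost-orbit $(x_n)$ of $f$ converges weakly if and only if
$x_{n+1}-x_n\wto0$. In that case the limit is a fixpoint of $f$.
\end{corollary}

The theorem also extends to continuous time. A \emph{non-expansive semigroup} on
$C$ is a family $(S_t)_{t\ge0}$ of non-expansive functions $C\to C$ such that
$S_0=\id$, $S_{s+t}=S_s\circ S_t$, and $t\mapsto S_t(x)$ is continuous for each
$x$.

\begin{corollary}[Semigroups]
\label{co:semigroup}
Let $u(t)=S_t(x)$ be a bounded trajectory of a non-expansive semigroup on $C$.
As $T\to\infty$, the averages $\frac1T\int_\tau^{\tau+T}u(t)\,dt$ converge
weakly, uniformly in $\tau\ge0$, to a common fixpoint of the $S_t$.
\end{corollary}

\section{The Roles of Convexity and Smoothness}
\label{se:limits}

\subsection{Dampened Iteration}

With $\sum_n\beta_n=\infty$ and suitable further conditions on the parameters,
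iteration~\eqref{eq:mann} converges in norm in uniformly smooth
spaces~\cite{KX}. It also converges for monotone functions on
$\R^d_{\ge0}$~\cite{BGKPW}. In view of Theorem~\ref{th:mann}, one might expect
smoothness to be dispensable here as well. This is not so, whatever the
parameters.

\begin{proposition}[Dampening can oscillate]
\label{pr:dampened}
Let a scheme with $\sum_n\beta_n=\infty$ be given. There are a triangle
$C\subseteq\R^2$ containing $0$ and a function $f\colon C\to C$ such that:
\begin{enumerate}
\item[(1)] $f$ is monotone for the pointwise order and has a fixpoint;
\item[(2)] $f$ is non-expansive both for the supremum norm and for a uniformly
  convex norm;
\item[(3)] iteration~\eqref{eq:mann} with $f_n=f$ and $x_0=0$ does not converge
  to a fixpoint.
\end{enumerate}
\end{proposition}

The unit balls of the two norms have a corner in the direction of the fixpoint
set, so there are several non-expansive projections onto that set. The function
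switches between two of them at finer and finer scales, and the dampened
iteration follows the switches.

Negative values occur in this example. It shows that the convergence theorem
of~\cite{BGKPW} for known functions does not extend to general monotone and
non-expansive functions of mixed sign, which bears on the extension to negative
rewards proposed there. The function has infinitely many linear pieces, so the
example says nothing about finite Markov decision processes.

Together with Theorem~\ref{th:mann}, this settles which schemes work.

\begin{theorem}[Characterisation of convergent schemes]
\label{th:char}
For a scheme $((\alpha_n),(\beta_n))$, the following are equivalent.
\begin{enumerate}
\item[(1)] Whenever Assumptions~\ref{as:space} and~\ref{as:mann} hold with
  $f_n=f$, the iterates converge weakly to a fixpoint of $f$.
\item[(2)] $\sum_n\alpha_n(1-\alpha_n)=\infty$ and $\sum_n\beta_n<\infty$.
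\end{enumerate}
\end{theorem}

\subsection{Undampened Iteration}

Reich's theorem assumes both convexity and smoothness, and we have removed the
second. The first cannot be removed instead, as a simple variation on the
example of Genel and Lindenstrauss~\cite{GL} shows.

\begin{proposition}[Smoothness does not replace convexity]
\label{pr:smooth}
There are a uniformly smooth space isomorphic to $\ell^2$, a bounded closed
convex subset $C$, and a non-expansive $f\colon C\to C$ with a fixpoint, such
that for some $x_0$ the iteration $x_{n+1}=\frac12(x_n+f(x_n))$ does not
converge weakly.
\end{proposition}

Thus the two kinds of iteration rely on dual geometric properties.

\begin{center}
\small
\begin{tabular}{l@{\qquad}l@{\qquad}l}
  & uniformly convex & uniformly smooth\\ \hline
  undampened & converges weakly (Thm.~\ref{th:mann})
             & can diverge (Prop.~\ref{pr:smooth})\\
  dampened   & can diverge (Prop.~\ref{pr:dampened})
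             & converges in norm~\cite{KX}
\end{tabular}
\end{center}

\section{Conclusion}
\label{se:conclusion}

\paragraph{Related Work.}
The closest results are the weak convergence and ergodic theorems of
Reich~\cite{Reich} and Bruck~\cite{Bruck79,Bruck81}, and their variants under
Opial's condition~\cite{Opial,Hirano} or the Kadec--Klee property of the
dual~\cite{GKKR,KKR}. All of them use their additional hypothesis to identify
the weak limit. Some also treat asymptotically non-expansive functions, which we
do not.

Most of our ingredients come from this literature.
Lemmas~\ref{le:affine}, \ref{le:kakutani}, \ref{le:stationary}
and~\ref{le:convex} are known, and we prove them only for completeness. The
residual estimate in Theorem~\ref{th:mann} is Groetsch's~\cite{Groetsch}. The
use of late block averages in ergodic theorems goes back
to~\cite{Bruck79,Hirano}. Lemma~\ref{le:mix} amounts to the classical lemma in
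an ultrapower of $X$, a standard setting in metric fixpoint theory~\cite{GK},
and iterated limits are familiar from spreading models~\cite{BS}. The new step
is the exchange argument in the proof of Theorem~\ref{th:principle}. The
oscillation across scales in Proposition~\ref{pr:dampened} is in the spirit of
Vigeral's stochastic game without an asymptotic value~\cite{Vigeral}.

In finite dimension, undampened Mann iteration converges for every
norm~\cite{Ishikawa}, and the dampened iteration of~\cite{BGKPW} has been
extended to chaotic updates and simple stochastic games~\cite{BGKW}. A recent
preprint establishes the existence of fixpoints on bounded closed convex sets in
all reflexive spaces~\cite{OpenAI}. Proposition~\ref{pr:smooth} shows that
convergence of Mann iteration does not reach that far.

\paragraph{Future Work.}
Our positive results give convergence to some fixpoint. They give no rate, and
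they do not single out a least one. They also do not cover the supremum norm on
an infinite state space, where they are false: for the shift on $\ell^\infty$,
the first coordinates of the Mann iterates with $\alpha_n=\frac12$ are the Euler
means of an arbitrary bounded sequence. It would be interesting to know which
restrictions restore convergence there. Other natural questions are whether the
exchange argument extends to asymptotically non-expansive functions and to
non-commutative amenable semigroups.

\appendix

\section{Proofs for \S\ref{se:prelim} (Preliminaries and Notation)}

\begin{proof}[of Lemma~\ref{le:sum}]
Let $H$ be the Hilbert norm and $\|\cdot\|$ the sum, so that
$H\le\|\cdot\|\le KH$ for some $K$. Suppose $\|x_n\|=\|y_n\|=1$ and
$\|x_n+y_n\|\to2$. We have to show $x_n-y_n\to0$.

Both summands satisfy the triangle inequality, so
$H(x_n)+H(y_n)-H(x_n+y_n)\to0$. Since $H(x_n),H(y_n)\in[1/K,1]$, the angle
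between $x_n$ and $y_n$ tends to $0$. Thus $x_n-\lambda_ny_n\to0$ for
$\lambda_n=H(x_n)/H(y_n)$. Taking norms gives $\lambda_n\to1$. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{le:affine}]
We may assume $\eps\le R$. Put $\eta=\frac12\eps\,\delta(\eps/R)$. Suppose that
the conclusion fails for some $t$, which then lies in $(0,1)$. Put $r=\|x-y\|$,
$z=tx+(1-t)y$, and
\[
  a=\frac{g(x)-g(z)}{1-t},\qquad b=\frac{g(z)-g(y)}{t}.
\]
Then $\|a\|,\|b\|\le r$ and $(1-t)a+tb=g(x)-g(y)$. Moreover,
\[
  t(1-t)\|b-a\|=\|g(z)-t\,g(x)-(1-t)\,g(y)\|>\eps .
\]
This implies both $\|a-b\|\ge(\eps/R)\,r$ and $2t(1-t)r>\eps$. By~\eqref{eq:uc},
\[
  \|g(x)-g(y)\|\le r-\eps\,\delta(\eps/R)<r-\eta,
\]
contrary to the hypothesis. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{le:kakutani}]
Put
\[
  u=\frac{x_{k_1}+\dots+x_{k_N}}N-p,\qquad
  v=\frac{x_{k_{N+1}}+\dots+x_{k_{2N}}}N-p,
\]
and let $\Lim$ range over $k_1,\dots,k_{2N}$. Then $\Lim\|u\|=\Lim\|v\|=r_N$ and
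$\Lim\|\frac12(u+v)\|=r_{2N}$. If $r_N=0$ there is nothing to prove.

Fix $k_1,\dots,k_N$ and choose $\varphi\in X^*$ with $\|\varphi\|\le1$ and
$\varphi(u)=\|u\|$. Since $\lim_{k\to\U}\varphi(x_k)=\varphi(p)$, the inner $N$
limits send $\varphi(v)$ to $0$. So they send $\|u-v\|\ge\varphi(u-v)$ to a
value that is at least $\|u\|$. Taking the outer limits gives
$\Lim\|u-v\|\ge r_N$.

Let $r_N<\rho<2r_N$. For most indices, $\|u\|,\|v\|<\rho$ and $\|u-v\|>\rho/2$,
and hence $\|\frac12(u+v)\|\le\rho\,(1-\delta(\frac12))$. Take the limit and let
$\rho$ decrease to $r_N$. \qed
\end{proof}

\section{Proofs for \S\ref{se:principle} (A Weak Convergence Principle)}

\begin{proof}[of Lemma~\ref{le:stationary}]
(1) By induction it suffices to consider $z_i=tw_i+(1-t)w_i'$, where $(w_i)$ and
$(w_i')$ are stationary. We have
\[
  \|w_i-w_i'\|-\|g(w_i)-g(w_i')\|\le\|g(w_i)-w_i\|+\|g(w_i')-w_i'\|,
\]
and the right-hand side has limit $0$ along $\V$. By Lemma~\ref{le:affine},
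\[
  \lim_\V\|g(z_i)-t\,g(w_i)-(1-t)\,g(w_i')\|=0 .
\]
Using stationarity once more gives $\lim_\V\|g(z_i)-z_i\|=0$.

(2) Let $p$ be a weak cluster point and take $\U$ as in Lemma~\ref{le:kakutani}.
By~(1), the family $w=\frac1N(x_{k_1}+\dots+x_{k_N})$ is stationary for $g$.
Taking $\Lim$ in
\[
  \|g(p)-p\|\le2\|w-p\|+\|g(w)-w\|
\]
gives $\|g(p)-p\|\le2r_N$ for all $N$. Hence $g(p)=p$. \qed
\end{proof}

\section{Proofs for \S\ref{se:mann} (Mann Iteration)}

\begin{proof}[of Theorem~\ref{th:mann}]
Let $z$ be a fixpoint of $f$. Put $g_n=\alpha_n\,\id+(1-\alpha_n)f$,
$\eps_n=(1-\alpha_n)\|f_n(x_n)-f(x_n)\|$ and $d_n=\|x_n-z\|$.

\emph{The sequence is an almost-orbit.} From~\eqref{eq:mann},
\[
  d_{n+1}\le(1-\beta_n)d_n+\beta_n\|z\|+\eps_n .
\]
So $d_n\le R$ for all $n$, where $R=\max(d_0,\|z\|)+\sum_k\eps_k$. The one-step
errors $\theta_n=\|x_{n+1}-g_n(x_n)\|$ satisfy
$\theta_n\le\beta_n(R+\|z\|)+\eps_n$, so they are summable. Thus $(x_n)$ is an
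almost-orbit of $(g_n)$.

\emph{The residuals vanish.} Put $\rho_n=\|x_n-f(x_n)\|$. For $y=g_n(x_n)$ we
have
\[
  \|y-f(y)\|\le\|y-f(x_n)\|+\|x_n-y\|=\alpha_n\rho_n+(1-\alpha_n)\rho_n=\rho_n .
\]
Hence $\rho_{n+1}\le\rho_n+2\theta_n$, and $\rho_n$ converges to some
$\rho\le2R$.

Suppose $\rho>0$. For large $n$ we have $\rho_n\ge\rho/2$ and therefore
$d_n\ge\rho/4$. Apply~\eqref{eq:uc} with $a=x_n-z$, $b=f(x_n)-z$, $r=d_n$ and
$\eps=\rho/(2R)$. This gives
\[
  d_{n+1}\le d_n-\frac\rho2\,\delta\Bigl(\frac\rho{2R}\Bigr)\,\alpha_n(1-\alpha_n)+\theta_n .
\]
Summing over $n$ contradicts~\eqref{eq:params}. So $\rho=0$.

Finally, $\|g_j(x_n)-x_n\|\le\rho_n\to0$ for each $j$. By
Theorem~\ref{th:principle}, $(x_n)$ converges weakly to a common fixpoint of the
$g_j$. Since some $\alpha_j$ is less than $1$, this is a fixpoint of $f$. \qed
\end{proof}

\begin{proof}[of Corollary~\ref{co:sampled}]
We use Pisier's theorem~\cite{Pisier}: for a uniformly convex space there are
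$r\in(1,2]$ and $K$ such that every finite martingale difference sequence
$(\zeta_k)$ in the space satisfies
$\E\|\sum_k\zeta_k\|^r\le K\sum_k\E\|\zeta_k\|^r$.

Put $U_0=0$ and $U_n=\frac1n(\xi_1+\dots+\xi_n)$. Then
$\E\|U_n\|=O(n^{1/r-1})$, so $\sum_n\|U_n\|/(n+1)<\infty$ almost surely. The
martingale $\sum_{k\le n}\xi_k/k$ converges in $L^r$, and hence almost surely.
By Kronecker's lemma, $U_n\to0$ almost surely. Fix an outcome with both
properties.

The sequence $z_n=x_n-U_n$ satisfies
\[
  z_{n+1}=\frac n{n+1}\,z_n+\frac1{n+1}\,f(z_n+U_n).
\]
This is~\eqref{eq:mann} with $C=X$, $\alpha_n=\frac n{n+1}$, $\beta_n=0$ and
$f_n(y)=f(y+U_n)$. Since $\|f_n(z_n)-f(z_n)\|\le\|U_n\|$, Theorem~\ref{th:mann}
shows that $(z_n)$ converges weakly to a fixpoint. So does $x_n=z_n+U_n$. \qed
\end{proof}

\section{Proofs for \S\ref{se:ergodic} (Kleene Iteration and the Ergodic Theorem)}

\begin{proof}[of Lemma~\ref{le:convex}]
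By induction it suffices to treat two almost-orbits $(y_n)$ and $(y_n')$, with
errors $e_m$ and $e_m'$. Put $D_n=\|y_n-y_n'\|$ and $z_n=ty_n+(1-t)y_n'$. For
$n\ge m$ and $g=f^{n-m}$,
\[
  D_n-e_m-e_m'\;\le\;\|g(y_m)-g(y_m')\|\;\le\;D_m .
\]
It follows that $(D_n)$ converges. Consequently
$\|y_m-y_m'\|-\|g(y_m)-g(y_m')\|$ tends to $0$ as $m\to\infty$, uniformly in
$n\ge m$. Given $\eps>0$, Lemma~\ref{le:affine} therefore yields
\[
  \|z_n-g(z_m)\|\le\eps+e_m+e_m'
\]
for all large $m$ and all $n\ge m$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{th:ergodic}]
Let $D$ be the diameter of $\{x_n\mid n\in\N_0\}$, and put
\[
  y^j_k=2^{-j}\sum_{i=0}^{2^j-1}x_{k+i},
  \qquad\text{so that}\qquad
  y^{j+1}_k=\tfrac12\bigl(y^j_k+y^j_{k+2^j}\bigr).
\]
A shift of an almost-orbit of $f$ is again one. By Lemma~\ref{le:convex},
$(y^j_k)_k$ is thus an almost-orbit of $f$ for each $j$. Choose
$K_0<K_1<K_2<\cdots$ such that
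\begin{equation}
  \label{eq:late}
  \|f^m(y^j_k)-y^j_{k+m}\|\le2^{-j}\qquad\text{for all }k\ge K_j\text{ and }m\ge0 .
\end{equation}
Call a sequence $(k_j)$ \emph{admissible} if it is non-decreasing and
$k_j\ge K_j$ for all $j$.

\emph{Step 1: for admissible $(k_j)$, the sequence $z_j=y^j_{k_j}$ converges
weakly to a fixpoint of $f$.} Put $m_j=k_{j+1}-k_j$ and
\[
  g_j=\tfrac12\bigl(f^{m_j}+f^{m_j+2^j}\bigr),
\]
a non-expansive function $C\to C$. By~\eqref{eq:late}, $g_j(z_j)$ is within
$2^{-j}$ of
\[
  \tfrac12\bigl(y^j_{k_{j+1}}+y^j_{k_{j+1}+2^j}\bigr)=z_{j+1}.
\]
So the bounded sequence $(z_j)$ is an almost-orbit of $(g_j)$. Again
by~\eqref{eq:late},
\[
  \|f(z_j)-z_j\|\le2^{-j}+\|y^j_{k_j+1}-y^j_{k_j}\|\le2^{-j}(1+D).
\]
For fixed $i$ this gives
$\|g_i(z_j)-z_j\|\le(m_i+2^i)\,\|f(z_j)-z_j\|\to0$ as $j\to\infty$. By
Theorem~\ref{th:principle}, $(z_j)$ converges weakly. The limit is a fixpoint of
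$f$ by Lemma~\ref{le:stationary}(2).

\smallskip
Let $p$ be the limit obtained for $k_j=K_j$. Fix $\varphi\in X^*$ and $\eps>0$.

\emph{Step 2: there are $j$ and $K$ with $|\varphi(y^j_k-p)|\le\eps$ for all
$k\ge K$.} Suppose not. Then for every $j$ there are arbitrarily large $k$ with
$|\varphi(y^j_k-p)|>\eps$. We build an admissible sequence in rounds.

A round begins at the first $j$ for which $k_j$ is not yet defined. Choose
$k_j\ge K_j$, not smaller than the previous terms, with
$|\varphi(y^j_{k_j}-p)|>\eps$. For $i=j+1,j+2,\dots$ put $k_i=\max(k_j,K_i)$,
and end the round at the first such $i$ with $k_i=K_i$. Every round ends,
because $K_i\to\infty$.

By Step~1, $(y^j_{k_j})_j$ converges weakly. It agrees with $(y^j_{K_j})_j$ at
infinitely many positions, so its limit is $p$. But
$|\varphi(y^j_{k_j}-p)|>\eps$ at the beginning of every round, a contradiction.

\emph{Step 3: arbitrary windows.} Take $j$ and $K$ from Step~2, and let
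$M=\sup_n|\varphi(x_n-p)|$. Any window $\{k,\dots,k+N-1\}$ consists of at most
$K$ indices below $K$, followed by blocks of length $2^j$ that start at indices
$\ge K$, followed by fewer than $2^j$ further indices. Hence
\[
  \Bigl|\varphi\Bigl(\frac1N\sum_{i=0}^{N-1}x_{k+i}-p\Bigr)\Bigr|
  \le\eps+\frac{(K+2^j)\,M}{N}
\]
for all $k$ and $N$. This proves the theorem. \qed
\end{proof}

\begin{proof}[of Corollary~\ref{co:kleene}]
The condition is clearly necessary. Assume that it holds, and let $p$ be given
by Theorem~\ref{th:ergodic}. For $\varphi\in X^*$ and $\eps>0$, choose $N$ such
that $A_k=\frac1N\sum_{i<N}x_{k+i}$ satisfies $|\varphi(A_k-p)|\le\eps$ for all
$k$. For this fixed $N$, the condition gives $\varphi(x_k-A_k)\to0$. So
$\limsup_k|\varphi(x_k-p)|\le\eps$. \qed
\end{proof}

\begin{proof}[of Corollary~\ref{co:semigroup}]
Fix $h>0$ and put $v_k=\frac1h\int_0^hu(kh+s)\,ds\in C$. For each $s$, the
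sequence $(u(kh+s))_k$ is a bounded orbit of $S_h$. By Lemma~\ref{le:convex},
the Riemann sums for $v_k$ over a fixed partition of $[0,h]$ form an
almost-orbit of $S_h$. Since $\|u(kh+s)-u(kh+s')\|\le\|u(s)-u(s')\|$, these sums
converge to $v_k$ uniformly in $k$ as the partition is refined. A uniform limit
of almost-orbits is an almost-orbit, so $(v_k)$ is one.

By Theorem~\ref{th:ergodic}, the averages of $N$ consecutive $v_k$ converge
weakly to a fixpoint $p_h$ of $S_h$, uniformly in the starting index. The
average of $u$ over $[\tau,\tau+T]$ differs from such an average, with
$N=\lfloor T/h\rfloor$, by $O(h/T)$ uniformly in $\tau$. So it converges to
$p_h$ as well. In particular, $p_h$ does not depend on $h$. \qed
\end{proof}

\section{Proofs for \S\ref{se:limits} (The Roles of Convexity and Smoothness)}

\begin{proof}[of Proposition~\ref{pr:dampened}]
Describe a point $(u,v)\in\R^2$ by the coordinates $s=\frac12(u+v)$ and
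$y=\frac12(u-v)$. The supremum norm of $(u,v)$ is $|s|+|y|$. Our second norm is
$\sqrt{s^2+y^2}+|y|$, which is uniformly convex by Lemma~\ref{le:sum}. Both
norms are at least $|s|+|y|$, and both equal $|s|$ when $y=0$.

Let $\gamma\colon\R\to\R$ be $1$-Lipschitz with $|\gamma(e)|\le|e|/2$; we choose
it below. In the coordinates $(s,y)$, put
\[
  C=\{(s,y)\mid 0\le y\le1,\ |s|\le y/2\},\qquad
  f(s,y)=\bigl(s+\gamma(1-y),\,1\bigr).
\]
Then $f$ maps $C$ into $C$, and its fixpoints are the points of $C$ with $y=1$.
It is non-expansive for both norms, because
$|\Delta s+\Delta\gamma|\le|\Delta s|+|\Delta y|$. As $\gamma$ is $1$-Lipschitz,
$s+\gamma(1-y)$ is non-decreasing in $u$ and in $v$. So $f$ is monotone. This
proves (1) and (2).

Write $x_n=(s_n,y_n)$ and $e_n=1-y_n\in[0,1]$. The iteration reads
\[
  y_{n+1}=(1-\beta_n)\bigl(y_n+(1-\alpha_n)e_n\bigr),\qquad
  s_{n+1}=(1-\beta_n)\bigl(s_n+(1-\alpha_n)\gamma(e_n)\bigr).
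\]
The sequence $(e_n)$ does not depend on $\gamma$. If it does not tend to $0$,
then (3) holds with $\gamma=0$. So assume $e_n\to0$.

Put $b_1=1$ and proceed inductively for $j=1,2,\dots$ as follows.
\begin{itemize}
\item Choose $m_j\ge j$ such that $e_n\le b_j$ for all $n\ge m_j$.
\item Choose $n_j>m_j$ with $\prod_{n=m_j}^{n_j-1}(1-\beta_n)\le1/j$. This is
  possible because $\sum_n\beta_n=\infty$.
\item Choose $a_j\in(0,b_j]$ not exceeding any positive $e_n$ with
  $m_j\le n<n_j$, and put $b_{j+1}=a_j/3$.
\end{itemize}
Let $\sigma_j=(-1)^j$. Define $\gamma(e)=\sigma_je/2$ on $[a_j,b_j]$, and
interpolate linearly on $[b_{j+1},a_j]$, where the slope is then $\pm1$. Put
$\gamma(e)=0$ for $e\le0$ and $\gamma(e)=\sigma_1e/2$ for $e\ge1$. This function
is $1$-Lipschitz and satisfies $|\gamma(e)|\le|e|/2$.

For $m_j\le n<n_j$ we have $\gamma(e_n)=\sigma_je_n/2$, and therefore
\[
  s_{n+1}-\tfrac12\sigma_jy_{n+1}=(1-\beta_n)\bigl(s_n-\tfrac12\sigma_jy_n\bigr).
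\]
Since $|s-\frac12\sigma_jy|\le1$ on $C$, it follows that
$|s_{n_j}-\frac12\sigma_jy_{n_j}|\le1/j$. As $y_n\to1$, both $\frac12$ and
$-\frac12$ are cluster points of $(s_n)$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{th:char}]
Theorem~\ref{th:mann} shows that (2) implies (1). Assume (1). By
Proposition~\ref{pr:dampened}, $\sum_n\beta_n<\infty$. Now let $f$ be the
rotation of the Euclidean plane by a right angle, whose only fixpoint is $0$,
and let $x_0\neq0$. Then
\[
  \|x_{n+1}\|^2=(1-\beta_n)^2\bigl(1-2\alpha_n(1-\alpha_n)\bigr)\|x_n\|^2 .
\]
All factors are positive and $\prod_n(1-\beta_n)>0$. So $x_n\to0$ forces
$\sum_n\alpha_n(1-\alpha_n)=\infty$. \qed
\end{proof}

\begin{proof}[of Proposition~\ref{pr:smooth}]
Genel and Lindenstrauss~\cite{GL} construct a bounded closed convex set
$K\subseteq\ell^2$, a non-expansive $T\colon K\to K$ and a point $y_0\in K$ such
that $y_{n+1}=\frac12(y_n+T(y_n))$ does not converge in norm. The function $T$
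has a fixpoint $z$, like every non-expansive function on such a set~\cite{GK}.
By Theorem~\ref{th:mann}, $\|y_n-T(y_n)\|_2\to0$, and hence
$\|y_{n+1}-y_n\|_2\to0$.

A norm cluster point of $(y_n)$ would be a fixpoint. Distances to fixpoints do
not increase, so it would be the limit of $(y_n)$. Thus there is none, and some
subsequence $(y_{n_k})$ has all mutual distances at least some $c>0$. Let
$\gamma(y)$ be the distance from $y$ to $\{y_{n_k}\mid k\text{ even}\}$. Then
$\gamma$ is $1$-Lipschitz, and $\gamma(y_{n_k})$ is $0$ for even $k$ and at
least $c$ for odd $k$.

Give $\ell^2\times\R$ the norm whose unit ball is the Minkowski sum of the
Hilbert unit ball and the segment $\{0\}\times[-1,1]$. The dual norm is the
Hilbert norm plus the absolute value of the last coordinate, which is uniformly
convex by Lemma~\ref{le:sum}. By the duality between the two properties, our
norm is uniformly smooth. It satisfies
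\[
  \|y\|_2\le\|(y,s)\|\le\max(\|y\|_2,|s|).
\]
Consequently $f(y,s)=(T(y),\gamma(y))$ is non-expansive on
$C=K\times[0,\operatorname{diam}K]$. It has the fixpoint $(z,\gamma(z))$.

Starting from $(y_0,0)$, the Mann iterates are $(y_n,s_n)$ with
$s_{n+1}=\frac12(s_n+\gamma(y_n))$. Therefore
\[
  |s_{n+1}-\gamma(y_{n+1})|\le\tfrac12|s_n-\gamma(y_n)|+\|y_{n+1}-y_n\|_2 ,
\]
and so $s_n-\gamma(y_n)\to0$. Hence the last coordinate $s_n$ diverges, and the
iterates do not converge weakly. \qed
\end{proof}

\end{document}
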